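\documentclass[10pt]{article}
\usepackage{geometry,bm,amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\def\P{\mathcal{P}}\def\A{\mathcal{A}}\def\K{\mathcal{K}}\def\II{\mathcal{I}}\def\G{\mathcal{G}}
\def\E{\mathbb{E}}\def\Pf{p_{\mathrm{fail}}}
\def\M{\bm{M}}\def\X{\bm{X}}\def\Y{\bm{Y}}\def\Z{\bm{Z}}\def\U{\bm{U}}\def\V{\bm{V}}
\def\B{\bm{B}}\def\D{\bm{D}}\def\F{\bm{F}}\def\H{\bm{H}}\def\I{\bm{I}}\def\N{\bm{N}}
\def\bP{\bm{P}}\def\Q{\bm{Q}}\def\bS{\bm{S}}\def\W{\bm{W}}
\def\e{\bm{e}}\def\y{\bm{y}}\def\ba{\bm{a}}

\title{The Sharp Threshold for Incoherent Matrix Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, with the exact leading constant, how many random entries nuclear norm minimization needs to complete an incoherent matrix. For an $n\times n$ matrix of rank $r$ with standard incoherence parameter $\mu_0$, the best previous guarantees require $C\mu_0rn\log n$ entries, where $C$ is large or unspecified. We prove that worst-case recovery has a sharp threshold at the sampling probability $1-(nr)^{-\mu_0r/n}$, for all $r$ and $\mu_0$. In the sparse regime this amounts to $(1+o(1))\,\mu_0rn\log(nr)$ entries, and if $\mu_0>1$ no method can do with fewer. We also find the exact exponent of the failure probability. When $\mu_0r$ exceeds a certain subpolynomial function of $n$, we locate the threshold up to an additive $O(\mu_0rn)$ entries, and we show that this refinement is false in rank one. The proof replaces the golfing scheme with a Kaczmarz iteration averaged over all orderings of the sample. The results hold for rectangular matrices, and they also give the sharp threshold for recovering a clustering from its partially observed affinity matrix.
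\end{abstract}

\section{Introduction}

In matrix completion one sees a random subset of the entries of a low-rank matrix and must fill in the rest. Chen~\cite{chen} proved that nuclear norm minimization does this from $O(\mu_0rn\log^2n)$ entries, assuming only the standard incoherence condition with parameter $\mu_0$. Ding and Chen~\cite{dc} reduced one logarithm to $\log(\mu_0r)$. Very recently Hariri~\cite{hariri} and Yan et al.~\cite{yan} removed it, reaching the order $\mu_0rn\log n$ of the lower bound of Cand\`es and Tao~\cite{ct}.

These results do not say where the transition from failure to success occurs. In particular, they leave open whether the convex relaxation needs a constant factor more data than an exhaustive search.

In this paper we show that the transition occurs at
\[
(1+o(1))\,\mu_0rn\log(nr)
\]
entries whenever this number is $o(n^2)$, and we give the threshold in the remaining range as well. The obstruction is a coupon collector effect. The matrix has $nr$ row coefficients, and each may be visible in only about $n/(\mu_0r)$ entries. We prove that once the sample is slightly larger than is needed to see all these coefficients, the convex program recovers any given $\mu_0$-incoherent matrix. No assumption is made on joint incoherence or on the singular values.

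To obtain the constant $1$, essentially the whole sample must serve the rows and the columns at the same time. We achieve this by running a Kaczmarz iteration through the sample and averaging over all orderings. Two estimates carry the proof:
\begin{enumerate}
\item a second moment bound, showing that the averaged iteration contracts at the coupon collector rate;
\item a Lyapunov function, showing that the row, column and entry norms of the unaveraged iteration have tails with the same exponent.
\end{enumerate}

\paragraph*{Related work}
The analysis of matrix completion by dual certificates begins with~\cite{cr,ct}. The golfing scheme is due to Gross~\cite{gross}; see also~\cite{recht}. Our use of the $\ell_{\infty,2}$ norm follows~\cite{chen}. Hariri~\cite{hariri} bounds a truncated Neumann series by trace moments. The work closest to ours is that of Yan et al.~\cite{yan}. They build a certificate from $U$-statistics over distinct samples, represent its terms through a random permutation, and apply Jensen's inequality with a moment order that depends on the degree, as in~\cite{ct}. Our certificate is a weighted sum of $U$-statistics of the same kind, and we use random orderings for the same purpose. The difference is that we sum the series into a Kaczmarz iteration~\cite{sv} before estimating it. Symmetrized products of Kaczmarz steps also appear in~\cite{rr}. For generic matrices of fixed rank, a sharp threshold for identifiability is given in~\cite{gjjv}, without a recovery algorithm.

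\paragraph*{Organization}
Section~\ref{sec:main} states the main theorem, the matching lower bound and the resulting thresholds. Section~\ref{sec:ext} gives two extensions. Section~\ref{sec:proof} proves the main theorem, and Section~\ref{sec:disc} lists what remains open. The remaining proofs are in the appendix.

\paragraph*{Notation}
Vectors and matrices are in bold, and $\e_i$ is a standard basis vector. We write $\|\Z\|$, $\|\Z\|_F$ and $\|\Z\|_*$ for the spectral, Frobenius and nuclear norms, $\|\Z\|_\infty$ for the largest absolute entry, and $\|\Z\|_{\infty,2}$ for the largest $\ell_2$ norm of a row or column. The entrywise product is $\circ$. Logarithms are natural, and $c,c_0,c_1,\dots$ are positive universal constants; the value of $c$ may change from line to line.

\section{Main Results}\label{sec:main}

Let $\M\in\mathbb R^{n_1\times n_2}$ have rank $r\ge1$ and compact SVD $\U\bm\Sigma\V^\top$. Each entry belongs to the observed set $\Omega$ independently with probability $p$. We study the program
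\begin{equation}\label{eq:nnm}
\min_{\X}\ \|\X\|_*\quad\text{s.t.}\quad X_{ij}=M_{ij}\ \text{ for }(i,j)\in\Omega,
\end{equation}
and say that it \emph{fails} unless $\M$ is its unique optimal solution. The \emph{standard incoherence} condition with parameter $\mu_0\in[1,\min\{n_1,n_2\}/r]$ is
\begin{equation}\label{eq:inc}
\max_i\|\U^\top\e_i\|_2^2\le\frac{\mu_0r}{n_1},\qquad\max_j\|\V^\top\e_j\|_2^2\le\frac{\mu_0r}{n_2}.
\end{equation}
Throughout we set
\[
n:=\max\{n_1,n_2\},\qquad\theta:=\frac{\mu_0r}{\min\{n_1,n_2\}}.
\]

\begin{thm}\label{thm:main}
There are universal constants $c_0,c_1\ge1$ with the following property. Let $0<\epsilon\le\frac12$, and let $\M$ satisfy~\eqref{eq:inc} with $\theta\le\exp(-\epsilon^{-c_0})$. Then for every $p\in(0,1)$, the program~\eqref{eq:nnm} fails with probability at most
\begin{equation}\label{eq:main}
c_1\,nr\,(1-p)^{1/\theta-34}+\frac r\theta\,(1-p)^{(1-\epsilon)/\theta}
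\ \le\ (c_1+1)\,nr\,(1-p)^{(1-\epsilon)/\theta}.
\end{equation}
\end{thm}

The smallness of $\theta$ is automatic in the range covered by the earlier theorems, since $\theta\log n\le p$ forces $\theta\le1/\log n$. Corollary~\ref{cor:thr} below has no condition on $\theta$.

\subsection{Optimality of Theorem~\ref{thm:main}}

The following lower bound matches~\eqref{eq:main}. It refines the missed-row argument of~\cite[Theorem~1.7]{ct}, and yields $\log(nr)$ where that argument yields $\log n$.

\begin{prop}\label{prop:lower}
Suppose $\theta\le\frac12$, and let $\Lambda:=nr(1-p)^{1/\theta+4}$.
\begin{enumerate}
\item There is a rank-$r$ matrix obeying~\eqref{eq:inc} on which~\eqref{eq:nnm} fails with probability at least $1-e^{-\Lambda/2}$.
\item If $\mu_0>1$, then for every estimator there is a rank-$r$ matrix obeying~\eqref{eq:inc} on which the estimator errs with probability at least $1-e^{-\Lambda/4}$.
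\end{enumerate}
\end{prop}

Let $\Pf$ be the supremum of the failure probability of~\eqref{eq:nnm} over all rank-$r$ matrices obeying~\eqref{eq:inc}. In the next two results $n\to\infty$, while the other dimension, $r$, $\mu_0$ and $p$ may depend on $n$ in any way.

\begin{cor}[Sharp threshold]\label{cor:thr}
Let $p_*:=1-(nr)^{-\theta}$ and fix $\epsilon\in(0,1)$. If $p\ge\min\{1,(1+\epsilon)p_*\}$, then $\Pf\to0$. If $p\le(1-\epsilon)p_*$, then $\Pf\to1$.
\end{cor}

Since $p_*\le\theta\log(nr)$, it is always enough to have
\[
p\ge(1+\epsilon)\,\frac{\mu_0r\log(nr)}{\min\{n_1,n_2\}}.
\]

\begin{cor}[Critical window]\label{cor:win}
There is a universal constant $c_2>0$ for which the following holds. Let $p\le\frac12$, and define $\omega$ by $\log\frac1{1-p}=\theta\,(\log(nr)+\omega)$.
\begin{enumerate}
\item If $\omega\to-\infty$, then $\Pf\to1$. If $\omega\ge\log^{1-c_2}n$, then $\Pf\to0$.
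\item If $\mu_0r\ge\exp(\log^{1-c_2}n)$, then $\Pf\to0$ if and only if $\omega\to\infty$.
\end{enumerate}
\end{cor}

Some lower bound on $\mu_0r$ is needed in the second part.

\begin{prop}\label{prop:rankone}
Let $\M$ be the $(n-1)\times n$ all-ones matrix, so that $\mu_0=r=1$. If $\omega=\frac12\log\log n$, then~\eqref{eq:nnm} fails with probability tending to one.
\end{prop}

The two propositions are proved in Appendix~\ref{app:lower}, and the corollaries in Appendix~\ref{app:cor}.

\subsection{Consequences and Comparison with Prior Work}

For square matrices, the sufficient conditions known under~\eqref{eq:inc} alone are as follows.
\begin{center}
\begin{tabular}{ll}
\hline
 & Sufficient value of $np/(\mu_0r)$\\
\hline
Chen~\cite{chen} & $C\log^2n$\\
Ding and Chen~\cite{dc} & $C\log(2\mu_0r)\log n$\\
Hariri~\cite{hariri} & $2^{38}\log(2n)$\\
Yan et al.~\cite{yan} & $C\log(2n)$\\
Theorem~\ref{thm:main} & $(1+o(1))\log(nr)$\\
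\hline
\end{tabular}
\end{center}
The results of~\cite{hariri,yan} are stated at failure probability of order $n^{-3}$, and ours is sharp at that level too. Indeed, suppose $\theta\to0$ and $\log\frac1{1-p}=\alpha\theta\log(nr)$ for a fixed $\alpha>1$. Theorem~\ref{thm:main} and Proposition~\ref{prop:lower} then give
\[
\Pf=(nr)^{1-\alpha+o(1)}.
\]
If $\mu_0>1$, the minimax error probability over all estimators obeys the same formula. Thus, in the worst case, the convex relaxation loses nothing in the leading constant of the sample size or in the error exponent.

\section{Extensions}\label{sec:ext}

\subsection{A Fixed Number of Samples}

Suppose $m$ entries are drawn uniformly, with or without replacement. Then the failure probability is at most twice the bound~\eqref{eq:main} evaluated at $1-p=e^{-m/(n_1n_2)}$. To see this, note that this Bernoulli model is obtained by making a Poisson$(m)$ number of draws with replacement. That number is at most $m$ with probability at least $\frac12$, and extra observations never destroy success. Hence, as $\theta\to0$, it suffices to have $m\ge(1+\epsilon)\mu_0rn\log(nr)$.

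\subsection{Clustering from a Partially Observed Affinity Matrix}

Partition $n$ objects into clusters, and let $M_{ij}=1$ if $i$ and $j$ share a cluster and $M_{ij}=0$ otherwise. This example is used in~\cite{chen} to show the cost of joint incoherence. For it the threshold involves $\log n$ rather than $\log(nr)$.

\begin{cor}\label{cor:clu}
Let $0<\epsilon\le\frac12$, and suppose every cluster has at least $K\ge\exp(\epsilon^{-c_0})$ members. Then~\eqref{eq:nnm} fails with probability at most $cn(1-p)^{(1-\epsilon)K}$. If every cluster has exactly $K$ members, it fails with probability at least $1-\exp(-n(1-p)^K)$.
\end{cor}

For equal clusters of size $K\to\infty$, the threshold is therefore $\log\frac1{1-p}=(1+o(1))\frac{\log n}{K}$. The proof is in Appendix~\ref{app:cor}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We show that sampling is injective on the tangent space, and then construct an approximate dual certificate. Both steps use the averaged Kaczmarz iteration. Set
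\[
\lambda:=\log\frac1{1-p},\qquad d:=\frac\lambda\theta,\qquad\ell:=\log\frac1\theta .
\]
The inequality in~\eqref{eq:main} follows from $34\theta\le\epsilon$ and $r/\theta\le n$. We may assume $d\ge\log n$, since otherwise the first term of~\eqref{eq:main} exceeds one. We prove the theorem with $4\epsilon$ in place of $\epsilon$ in the exponent, assuming that $\epsilon$ is below a small universal constant and that $\ell\ge\epsilon^{-500}$. The stated form follows on dividing $\epsilon$ by a constant and taking $c_0$ large. Since $\theta\ge1/n$, our standing assumptions give
\begin{equation}\label{eq:stand}
d\ge\log n\ge\ell\ge\epsilon^{-500}.
\end{equation}

Let $\bP:=\U\U^\top$ and $\Q:=\V\V^\top$. All their entries are at most $\theta$ in absolute value. Define $\P_T\Z:=\bP\Z+\Z\Q-\bP\Z\Q$ and $\P_{T^\perp}\Z:=\Z-\P_T\Z$. The range $T$ of $\P_T$ has dimension at most $2nr$. The map $\P_\Omega$ sets the entries outside $\Omega$ to zero, and $\II$ is the identity on $T$.

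For an entry $a=(i,j)$, let $\B_a:=\P_T(\e_i\e_j^\top)$, and define an operator on $T$ by
\[
\A_a\Z:=\theta^{-1}Z_a\B_a .
\]
For $\Z\in T$ we have
\begin{equation}\label{eq:basic}
Z_a=\langle\Z,\B_a\rangle,\qquad\|\B_a\|_F^2\le2\theta,\qquad\theta\sum_a\A_a=\II.
\end{equation}
Consequently, for $0\le\eta\le1$,
\begin{equation}\label{eq:energy}
\|(\II-\eta\A_a)\Z\|_F^2\le\|\Z\|_F^2-2\eta(1-\eta)Z_a^2/\theta .
\end{equation}

\paragraph*{Subgradient Optimality Condition}
We use a form of the standard criterion of~\cite{gross,recht,chen}, proved in Appendix~\ref{app:opt}.

\begin{prop}\label{prop:opt}
The matrix $\M$ is the unique optimal solution of~\eqref{eq:nnm} if, for some $\xi>0$:
\begin{enumerate}
\item $\|\P_\Omega\Z\|_F\ge\xi\|\Z\|_F$ for all $\Z\in T$;
\item there is a matrix $\Y=\P_\Omega\Y$ with \textup{(a)} $\|\P_{T^\perp}\Y\|\le\frac12$ and \textup{(b)} $\|\P_T\Y-\U\V^\top\|_F\le\xi/4$.
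\end{enumerate}
\end{prop}

We will take $\xi:=\sqrt\theta/d$.

\paragraph*{The Averaged Kaczmarz Iteration}
Give each entry $a$ an independent Poisson process of \emph{arrivals} with rate $\lambda$ on the time interval $[0,1]$. Let $N_a$ be its number of arrivals, and let $\N:=(N_a)$. The set $\Omega:=\{a:N_a\ge1\}$ has the required distribution.

Let $\K^\eta_t$ be the product of the operators $\II-\eta\A_a$ over the arrivals up to time $t$, with later arrivals on the left. This is the Kaczmarz iteration with step size $\eta$. Define also the polynomial
\[
\Pi_s:=\sum_{k\ge0}\frac{(-s)^k}{k!}\sideset{}{^{\ne}}\sum\A_{a_1}\cdots\A_{a_k}.
\]
The inner sum is over ordered $k$-tuples of distinct arrivals, whose entries $a_1,\dots,a_k$ may coincide. Thus $\Pi_s$ depends only on $\N$, and $\Pi_0=\II$.

Given $\N$, the arrival times are independent and uniform. So $k$ specified arrivals occur before time $t$, in a specified order, with probability $t^k/k!$. Expanding the product gives
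\begin{equation}\label{eq:avg}
\E[\K^\eta_t\mid\N]=\Pi_{t\eta},\qquad
\E\Big[\sum_{\text{arrivals after }t}\A_a\K^\eta_t\,\Big|\,\N\Big]=-(1-t)\,\Pi'_{t\eta},
\end{equation}
where $\Pi'_s$ is the derivative in $s$.

From~\eqref{eq:energy} one gets a mean square contraction of only $e^{-d/2}$ for $\K^{1/2}_1$. Our first key lemma shows that averaging doubles this exponent.

\begin{lem}\label{lem:second}
For every fixed $\Z\in T$ and $s\in[0,1]$,
\[
\E\|\Pi_s\Z\|_F^2\le c\exp\big(-d+(1-s)^2d+34\theta d\big)\|\Z\|_F^2 .
\]
\end{lem}

\paragraph*{Injectivity on the Tangent Space}
Take $\eta=1-d^{-1/2}$. Sum Lemma~\ref{lem:second} over an orthonormal basis of $T$ and apply Markov's inequality. This shows that $\Pi_\eta$ has operator norm at most $\frac12$, except with probability $cnre^{-(1-34\theta)d}$. Also $\E e^{\ell N_a}\le e^d$, so $\max_aN_a\le d$ except with probability $n^2e^{d-\ell d}\le e^{-d}$. Suppose $\N$ has both properties.

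Run the iteration $\K^\eta$ from any $\Z\in T$. Let $a_k$ be the entry of the $k$-th arrival, and let $g_k$ be the value of that entry in the iterate just before this arrival. By~\eqref{eq:energy}, $\sum_kg_k^2\le\frac{\theta}{2\eta(1-\eta)}\|\Z\|_F^2$. Therefore
\[
\langle\Z,\Z-\K^\eta_1\Z\rangle=\frac\eta\theta\sum_kg_kZ_{a_k}
\le\|\Z\|_F\Big(\frac{\sqrt d}{2\theta}\sum_aN_aZ_a^2\Big)^{1/2}.
\]
By~\eqref{eq:avg}, the conditional expectation of the left side given $\N$ is at least $\frac12\|\Z\|_F^2$. It follows that $\|\Z\|_F^2\le2d^{3/2}\theta^{-1}\|\P_\Omega\Z\|_F^2$. Hence Condition~1 holds except with probability $c_1nre^{-(1-34\theta)d}$, which is the first term of~\eqref{eq:main}.

\paragraph*{Constructing the Dual Certificate}
Let $\N'$ count the arrivals in $(1-\epsilon,1]$, and let $s_0:=(1-\epsilon)^2$. For $0<s\le s_0$, put
\[
\eta(s):=\frac s{1-\epsilon}\le1-\epsilon,\qquad\D_s:=\K^{\eta(s)}_{1-\epsilon}(\U\V^\top).
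\]
The matrix $\N'$ is independent of $\D_s$, and its entries are Poisson with mean $\epsilon\lambda$. The certificate is
\[
\Y:=\frac1{\epsilon\theta}\int_0^{s_0}\E[\N'\circ\D_s\mid\N]\,\mathrm ds .
\]
It is supported on $\Omega$. Since $\theta^{-1}\P_T(\N'\circ\D_s)=\sum_aN'_a\A_a\D_s$, the second identity in~\eqref{eq:avg} gives
\begin{equation}\label{eq:tangent}
\P_T\Y=-\int_0^{s_0}\Pi'_s(\U\V^\top)\,\mathrm ds=\U\V^\top-\Pi_{s_0}(\U\V^\top).
\end{equation}
Since $\D_s\in T$, we also have
\begin{equation}\label{eq:normal}
\P_{T^\perp}\Y=\P_{T^\perp}\int_0^{s_0}\E[\X_s\mid\N]\,\mathrm ds,\qquad
\X_s:=\frac1{\epsilon\theta}(\N'-\E\N')\circ\D_s .
\end{equation}

\paragraph*{Lemmas on Matrix Norms}
We measure the iterates in the norm
\[
\|\Z\|_\diamond:=\max\big\{\|\Z\|_\infty/\theta,\ \|\Z\|_{\infty,2}/\sqrt\theta\big\}.
\]
Our second key lemma bounds a high moment of this norm, again with the coupon collector exponent. Write $L:=\log(1/\epsilon)$.

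\begin{lem}\label{lem:lyap}
Let $0<\eta\le1-\epsilon$, and set $q:=\frac{20L}{\eta(1-\eta)}$ and $\Gamma:=\exp\big(\frac{50L}{(1-\eta)^2}\big)$. Then for $t\in[0,1]$,
\[
\E\|\K^\eta_t(\U\V^\top)\|_\diamond^{2q}\le\Gamma^{2q}\,\frac r\theta\,e^{-(1-\epsilon)td}.
\]
\end{lem}

The last lemma passes from $\|\cdot\|_\diamond$ to the spectral norm. It follows from a theorem of Bandeira and van Handel~\cite{bvh}.

\begin{lem}\label{lem:spec}
For every fixed matrix $\Z$, we have
$\big(\E\|(\N'-\E\N')\circ\Z\|^d\big)^{1/d}\le c_3\,\theta d\,\ell^{-1/2}\|\Z\|_\diamond$.
\end{lem}

Lemmas~\ref{lem:second}--\ref{lem:spec} are proved in Appendix~\ref{app:lem}. We now show that Conditions 2(a) and 2(b) each fail with probability at most
\[
\delta:=\frac r\theta e^{-(1-3\epsilon)d}.
\]

\paragraph*{Validating Condition 2(b)}
We have $1-s_0\le2\epsilon$. By~\eqref{eq:tangent}, Lemma~\ref{lem:second} and Markov's inequality, Condition 2(b) fails with probability at most
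\[
c\,\frac{rd^2}\theta\exp(-d+4\epsilon^2d+34\theta d).
\]
This is at most $\delta$ by~\eqref{eq:stand}.

\paragraph*{Validating Condition 2(a)}
Fix $s$. Let $q$ and $\Gamma$ be as in Lemma~\ref{lem:lyap} for $\eta=\eta(s)$, and let $u:=\min\{2q,d\}$. Then
\[
\E\|\D_s\|_\diamond^u\le(e\Gamma)^u\,\frac r\theta\,e^{-(1-2\epsilon)d}.
\]
For $u=2q$ this follows directly from Lemma~\ref{lem:lyap}. For $u=d<2q$, that lemma and Jensen's inequality bound the left side by $\Gamma^dr/\theta$, which suffices. Applying Lemma~\ref{lem:spec} conditionally on $\D_s$, we obtain
\[
\E\big(\|\X_s\|/\tau(s)\big)^u\le\delta,\qquad\text{where }\ \tau(s):=\frac{c_3e\,\Gamma d}{\epsilon\sqrt\ell}\,e^{-\epsilon d/u}.
\]
As $(x-1)_+\le x^u$ for $x\ge0$, this gives $\E(\|\X_s\|-\tau(s))_+\le\delta\tau(s)$.

Next we integrate $\tau$. If $\eta(s)\le\frac12$, then $\Gamma\le\epsilon^{-200}$ and $u\le1/(\epsilon s)$. If $\eta(s)>\frac12$, then $\Gamma\le\exp(\epsilon^{-3})$ and $u\le\epsilon^{-2}$. Thus, by~\eqref{eq:stand},
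\[
\int_0^{s_0}\tau(s)\,\mathrm ds\le\frac{c\,\epsilon^{-203}}{\sqrt\ell}+\frac{cd}\epsilon\exp(\epsilon^{-3}-\epsilon^3d)\le\frac14 .
\]
Since $\P_{T^\perp}$ does not increase the spectral norm, \eqref{eq:normal} yields
\[
\|\P_{T^\perp}\Y\|\le\frac14+\int_0^{s_0}\E\big[(\|\X_s\|-\tau(s))_+\mid\N\big]\,\mathrm ds .
\]
The integral has expectation at most $\delta/4$. So Condition 2(a) fails with probability at most $\delta$.

Finally, $2\delta\le\frac r\theta e^{-(1-4\epsilon)d}$, and Theorem~\ref{thm:main} follows from Proposition~\ref{prop:opt}.\qed

\section{Discussion}\label{sec:disc}

We have found the worst-case threshold for nuclear norm minimization under standard incoherence, for all ranks and incoherence parameters. Three finer questions remain open here.

First, when $\mu_0r$ is small we bound the second-order term $\omega$ only by $\log^{1-c_2}n$, while Proposition~\ref{prop:rankone} gives a lower bound of order $\log\log n$ in rank one. We expect $O(\log\log n)$ to suffice. Second, when $\theta$ stays bounded away from zero, Corollary~\ref{cor:thr} says that $p$ must tend to one, but we do not determine the exact rate. Third, the lower bound uses a row space with a sparse basis. For random singular vectors the threshold may be much smaller.

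\appendix

\section{Proof of Proposition~\ref{prop:opt}}\label{app:opt}

Let $\H\ne0$ satisfy $\P_\Omega\H=0$. Then $\P_\Omega\P_T\H=-\P_\Omega\P_{T^\perp}\H$, so Condition~1 gives $\xi\|\P_T\H\|_F\le\|\P_{T^\perp}\H\|_*$. In particular $\P_{T^\perp}\H\neq0$. The subgradients of the nuclear norm at $\M$ are the matrices $\U\V^\top+\W$ with $\W\in T^\perp$ and $\|\W\|\le1$. Since $\langle\Y,\H\rangle=0$, we get
\begin{align*}
\|\M+\H\|_*-\|\M\|_*&\ge\langle\U\V^\top-\Y,\H\rangle+\|\P_{T^\perp}\H\|_*\\
&\ge\tfrac12\|\P_{T^\perp}\H\|_*-\tfrac\xi4\|\P_T\H\|_F\ge\tfrac14\|\P_{T^\perp}\H\|_*>0 .
\end{align*}

\section{Proofs of the Lemmas in Section~\ref{sec:proof}}\label{app:lem}

\subsection{Proof of Lemma~\ref{lem:second}}

Assume $\|\Z\|_F=1$. For a tuple of entries $\ba=(a_1,\dots,a_k)$, define
\[
\F(\ba):=\frac1{k!}\sum_{\pi}\A_{a_{\pi(1)}}\cdots\A_{a_{\pi(k)}}\Z,\qquad m_k:=\theta^k\sum_{\ba}\|\F(\ba)\|_F^2,
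\]
where $\pi$ runs over permutations. In particular $m_0=1$.

\paragraph*{An exact expansion}
We first show that
\begin{equation}\label{eq:chaos}
\E\|\Pi_s\Z\|_F^2=e^{-2sd}\sum_{k\ge0}\frac{(s^2d)^k}{k!}\,m_k .
\end{equation}
This is an instance of the Poisson chaos expansion~\cite{lp}; we verify it directly. By the multivariate Mecke formula~\cite{lp}, the sum of a function $f(\ba)$ over ordered $k$-tuples of distinct arrivals has expectation $\lambda^k\sum_{\ba}f(\ba)$.

Expand $\|\Pi_s\Z\|_F^2$ as a sum over pairs of tuples of arrivals. Consider the pairs of lengths $k+l$ and $k+l'$ that share exactly $k$ arrivals. The shared positions can be chosen in $\binom{k+l}k\binom{k+l'}k$ ways. Each unshared arrival contributes $\lambda\sum_a\A_a=d\,\II$. The shared arrivals, summed over their relative orders, contribute $k!\,d^km_k$. After multiplying by the coefficients in $\Pi_s$, these pairs contribute
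\[
\frac{(s^2d)^k}{k!}\,m_k\,\frac{(-sd)^{l+l'}}{l!\,l'!}.
\]
Summing gives~\eqref{eq:chaos}. The rearrangement is valid because $\|\A_a\|\le2$, so the absolute values of the terms sum to at most $9^{\sum_aN_a}$, which is integrable.

It remains to prove
\begin{equation}\label{eq:mk}
m_k\le c(1+34\theta)^k .
\end{equation}
Let $\gamma(a,b):=\langle\B_a,\B_b\rangle/\theta$, and call a row or a column a \emph{line}. For $a=(i,j)$ and $b=(i',j')$,
\[
\theta\gamma(a,b)=\mathbf 1_{i=i'}Q_{jj'}+P_{ii'}\mathbf 1_{j=j'}-P_{ii'}Q_{jj'} .
\]
Hence $|\gamma(a,b)|$ is at most $2$ if $a=b$, at most $1$ if $a\ne b$ share a line, and at most $\theta$ otherwise.

Call a tuple \emph{collinear} if all its entries lie in one line. Write $m_k=m'_k+m''_k$ for the contributions of the collinear and the non-collinear tuples. Note that $m''_0=m''_1=0$.

\paragraph*{Collinear tuples}
For $a=(i,j)$, the $i$-th row of $\B_a$ is $\e_j^\top\Q+P_{ii}\e_j^\top(\I-\Q)$, whose squared norm is at most $\theta+\theta^2$. So $\theta\sum_b\gamma(a,b)^2\le1+\theta$ when $b$ runs over the row of $a$, and likewise for its column. Moreover,
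\[
\|\A_{a_k}\cdots\A_{a_1}\Z\|_F^2\le\frac2\theta Z_{a_1}^2\prod_{l<k}\gamma(a_l,a_{l+1})^2 .
\]
The set of collinear tuples is invariant under permutations, so by convexity we may replace $\F(\ba)$ with this ordered product. Summing over $a_k,\dots,a_1$ in turn gives
\begin{equation}\label{eq:col}
m'_k\le4(1+\theta)^k .
\end{equation}

\paragraph*{Non-collinear tuples}
Let $\ba^{-l}$ be $\ba$ with its $l$-th entry deleted, and let $\phi_l:=\F(\ba^{-l})_{a_l}$. For a $k$-tuple,
\begin{equation}\label{eq:Frec}
\F(\ba)=\frac1{k\theta}\sum_l\phi_l\B_{a_l},\qquad\text{so}\qquad
\|\F(\ba)\|_F^2\le\frac1{k^2\theta}\sum_l\phi_l^2\sum_{l'}|\gamma(a_l,a_{l'})| .
\end{equation}
Here we used $2|\phi_l\phi_{l'}|\le\phi_l^2+\phi_{l'}^2$. Apply this to tuples of length $k+1$, with $k\geq1$, and sum over the non-collinear ones. By symmetry,
\begin{equation}\label{eq:step}
(k+1)m''_{k+1}\le\theta^k\sum_{(b,\ba)\text{ non-collinear}}\rho_{\ba}(b)\,\F(\ba)_b^2,\qquad
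\rho_{\ba}(b):=2+\sum_{l=1}^k|\gamma(a_l,b)| .
\end{equation}
We split this sum according to the $k$-tuple $\ba$. We will use the bound $\F(\ba)_b^2\le2\theta\|\F(\ba)\|_F^2$, which follows from~\eqref{eq:basic}.

\emph{Case 1: $\ba$ is non-collinear.} Then $k\ge2$, and two entries of $\ba$ differ in both coordinates. So at most two entries $b$ share a line with every $a_l$; call these special. We have
\[
\rho_{\ba}(b)\le k+1+\theta+\#\{l:a_l=b\}+\mathbf 1_{b\text{ special}} .
\]
It follows that
\[
\sum_b\rho_{\ba}(b)\F(\ba)_b^2\le\big(k+1+\theta+2\theta(k+2)\big)\|\F(\ba)\|_F^2\le(k+1)(1+3\theta)\|\F(\ba)\|_F^2 .
\]
This case contributes at most $(k+1)(1+3\theta)m''_k$ to~\eqref{eq:step}.

\emph{Case 2: $\ba$ is collinear.} Suppose $a_l=(i,j_l)$ for all $l$; the column case is symmetric. Then $b=(i',j)$ with $i'\ne i$. With $\nu_j:=\#\{l:j_l=j\}$, we have $\rho_{\ba}(b)\le2+\theta k+\nu_j$. By~\eqref{eq:Frec},
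\[
\F(\ba)_b=P_{i'i}\big((\I-\Q)\y\big)_j,\qquad\y:=\frac1{k\theta}\sum_l\phi_l\e_{j_l}.
\]
Now $\sum_{i'}P_{i'i}^2\le\theta$ and $\sum_j\nu_j=k$. Also $((\I-\Q)\y)_j^2\le2y_j^2+2\theta\|\y\|_2^2$, which we use for the term $\nu_j$. The sum over $b$ is therefore at most
\[
\theta\sum_j(2+3\theta k+2\nu_j)y_j^2
\le\frac1{k^2\theta}\sum_l\nu_{j_l}(2+3\theta k+2\nu_{j_l})\phi_l^2
\le\frac1{k^2\theta}\sum_l(4+3\theta k+14k\nu'_l)\phi_l^2 ,
\]
where $\nu'_l:=\nu_{j_l}-1$ counts the occurrences of $a_l$ in $\ba^{-l}$. The first inequality is Cauchy--Schwarz.

Sum the last expression over all $k$-tuples, collinear or not. For fixed $\ba^{-l}$,
\[
\sum_{a_l}\phi_l^2=\|\F(\ba^{-l})\|_F^2,\qquad\sum_{a_l}\nu'_l\phi_l^2\le2\theta k\|\F(\ba^{-l})\|_F^2 .
\]
So this case contributes at most $k^{-1}(4+3\theta k+28\theta k^2)m_{k-1}$ to~\eqref{eq:step}.

Together the two cases give
\[
m''_{k+1}\le(1+3\theta)m''_k+(4k^{-2}+31\theta)m_{k-1}.
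\]
Let $\bar m_k:=\max_{l\le k}\{m''_l+4(1+3\theta)^l\}$. By~\eqref{eq:col}, $m_l\le\bar m_k$ for $l\le k$. Hence $\bar m_{k+1}\le(1+34\theta+4k^{-2})\bar m_k$. Since $\prod_k(1+4k^{-2})$ converges, \eqref{eq:mk} follows.\qed

\subsection{Proof of Lemma~\ref{lem:lyap}}

Put $\kappa:=1-\eta\ge\epsilon$. For small $\epsilon$ we have $q\ge2$, $q\eta\le\epsilon^{-2}$ and $\epsilon^{-50}\le\Gamma\le\exp(\epsilon^{-3})$.

\paragraph*{The Lyapunov function}
For $\D\in T$, define the quadratic forms
\[
x_i:=\frac{\|\e_i^\top\D\Q\|_2^2}\theta,\quad z_i:=\frac{\|\e_i^\top\bP\D\|_2^2}\theta,\quad
x'_j:=\frac{\|\bP\D\e_j\|_2^2}\theta,\quad z'_j:=\frac{\|\D\Q\e_j\|_2^2}\theta .
\]
The variable $x_i$ moves only when row $i$ is sampled, and it determines the exponent. The variable $z_i$ makes many small moves, but it is driven by averages of $x$ and $z$. We add these averages to it as follows.

Let $\bS$ have entries $S_{ki}:=P_{ki}^2/\theta$. It is symmetric, its entries lie in $[0,\theta]$, and its row sums are at most one. The same then holds for each power $\bS^l$ with $l\ge1$. Set
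\[
\psi_k:=z_k+\sum_{l\ge1}\eta^l\sum_i(\bS^l)_{ki}(x_i+z_i),
\]
and define $\psi'_j$ in the same way from $\Q$, $x'$ and $z'$. The Lyapunov function is
\[
\Phi(\D):=\sum_i\big[x_i^q+(\Gamma\psi_i)^q\big]+\sum_j\big[(x'_j)^q+(\Gamma\psi'_j)^q\big].
\]

We have $\D=\D\Q+\bP\D(\I-\Q)$. Let
\[
\alpha_{ij}:=\frac{(\D\Q)_{ij}^2}{\theta^2},\quad\beta_{ij}:=\frac{(\bP\D(\I-\Q))_{ij}^2}{\theta^2},\quad
f_{ij}:=\frac{D_{ij}^2}{\theta^2},\quad w_j:=\Big(\sqrt{x'_j}+\sqrt{z'_j}\Big)^2 .
\]
The $j$-th column of $\bP\D(\I-\Q)$ has squared norm at most $\theta w_j$. Incoherence and Cauchy--Schwarz thus give
\begin{equation}\label{eq:ab}
\begin{gathered}
\alpha_{ij}\le x_i,\qquad\theta\sum_j\alpha_{ij}=x_i,\qquad\beta_{ij}\le w_j,\qquad\theta\sum_i\beta_{ij}\le w_j,\\
\theta\sum_j\beta_{ij}\le z_i,\qquad\theta\sum_jf_{ij}\le x_i+z_i .
\end{gathered}
\end{equation}
Since $\sqrt{f_{ij}}\le\sqrt{\alpha_{ij}}+\sqrt{\beta_{ij}}$, these bounds and their column versions imply
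\begin{equation}\label{eq:dom}
\|\D\|_\diamond^{2q}\le9^q\Phi,\qquad\theta\sum_af_a^q\le4^q\Big(\sum_ix_i^q+\sum_jw_j^q\Big)\le16^q\Phi .
\end{equation}

At $\D=\U\V^\top$ we have $x_i=z_i=P_{ii}/\theta\le1$, and these numbers sum to $r/\theta$. So $\psi_k\le2/\kappa$ and $\sum_k\psi_k\le2r/(\kappa\theta)$. The same holds for columns, and hence
\begin{equation}\label{eq:init}
9^q\,\Phi(\U\V^\top)\le4(18\Gamma/\kappa)^q\,r/\theta\le\Gamma^{2q}r/\theta .
\end{equation}

The iterate $\K^\eta_t(\U\V^\top)$ is a Markov jump process, and it is bounded by~\eqref{eq:energy}. Its generator is $d\cdot\G$, where
\[
\G\Phi(\D):=\theta\sum_a\big[\Phi(\D-\H_a)-\Phi(\D)\big],\qquad\H_a:=\eta\A_a\D .
\]
We will show that
\begin{equation}\label{eq:drift}
\G\Phi\le-(1-\epsilon)\Phi .
\end{equation}
The lemma then follows from Gr\"onwall's inequality, \eqref{eq:dom} and~\eqref{eq:init}. We treat the row terms of $\Phi$; the column terms are symmetric. We use the identities $\B_a\Q=\e_i\e_j^\top\Q$ and $\bP\B_a=\bP\e_i\e_j^\top$ for $a=(i,j)$.

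\paragraph*{Drift of $x_i^q$}
An arrival at $a=(i,j)$ leaves $x_{i'}$ unchanged for $i'\ne i$. Since $\eta Q_{jj}\le\theta$,
\[
x_i(\D-\H_a)\le x_i+\frac\eta{\theta^2}\big(D_{ij}^2-2D_{ij}(\D\Q)_{ij}\big)=x_i-\eta\alpha_{ij}+\eta\beta_{ij}.
\]
The $q$-th power of the right side is at most
\[
(x_i-\eta\alpha_{ij})^q+q\eta\beta_{ij}(x_i+\eta\beta_{ij})^{q-1}.
\]
Convexity in $\alpha_{ij}\in[0,x_i]$ gives
\[
(x_i-\eta\alpha_{ij})^q-x_i^q\le-\big(1-(1-\eta)^q\big)\alpha_{ij}x_i^{q-1}.
\]
Depending on whether $\beta_{ij}\le2x_i/\kappa$ or not, we have $x_i+\eta\beta_{ij}\le(1+2\eta/\kappa)x_i$ or $x_i+\eta\beta_{ij}\le(1-\kappa/2)\beta_{ij}$. Summing with~\eqref{eq:ab}, we find
\[
\G\sum_ix_i^q\le-\big(1-(1-\eta)^q\big)\sum_ix_i^q
+q\eta\Big(1+\frac{2\eta}\kappa\Big)^{q}\sum_iz_ix_i^{q-1}
+2q\eta\Big(1-\frac\kappa2\Big)^{q}\sum_jw_j^q .
\]
In the first term, $(1-\eta)^q\le\epsilon^{20}$. In the second, $(1+2\eta/\kappa)^q\le\exp(40L/\kappa^2)\le\epsilon^{10}\Gamma$ and $\sum_iz_ix_i^{q-1}\le\Phi/\Gamma$, so this term is at most $\epsilon^8\Phi$. In the third, $w_j\le(1+\Gamma^{-1/2})^2\max\{x'_j,\Gamma\psi'_j\}$ and $(1-\kappa/2)(1+\Gamma^{-1/2})^2\le e^{-\kappa/4}$. As $e^{-q\kappa/4}\le\epsilon^5$, this term is at most $2\epsilon^3\Phi$. Therefore
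\begin{equation}\label{eq:driftx}
\G\sum_ix_i^q\le-\sum_ix_i^q+3\epsilon^3\Phi .
\end{equation}

\paragraph*{Drift of $\psi_k$}
The form $\psi_k$ is positive semidefinite on $T$. Let $\langle\cdot,\cdot\rangle_k$ and $|\cdot|_k$ be its semi-inner product and seminorm. For $a=(i,j)$ we have $x_{i'}(\B_a)\le\mathbf 1_{i'=i}$ and $z_{i'}(\B_a)=S_{i'i}$. Hence
\begin{equation}\label{eq:jump}
|\H_a|_k^2\le\eta^2f_aW_{ki},\qquad\W:=(1+\eta)\sum_{l\ge1}\eta^{l-1}\bS^l .
\end{equation}
Note that $W_{ki}\le2\theta/\kappa$ and $\sum_kW_{ki}\le2/\kappa$. By the last bound in~\eqref{eq:ab} and the definition of $\psi_k$,
\begin{equation}\label{eq:qv}
\theta\sum_a|\H_a|_k^2\le\eta^2\sum_iW_{ki}(x_i+z_i)\le\eta(1+\eta)\psi_k .
\end{equation}
The increment of $\psi_k$ is $\Delta_{ka}:=-2\langle\D,\H_a\rangle_k+|\H_a|_k^2$. Since $\theta\sum_a\H_a=\eta\D$, we obtain
\begin{equation}\label{eq:lin}
\theta\sum_a\Delta_{ka}\le-\eta\kappa\psi_k .
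\end{equation}

For any $\Z\in T$ we have $z_i(\Z)\le\|\Z\|_F^2$ and $\theta\sum_ix_i(\Z)\le\|\Z\|_F^2$. So the operator $\Psi$ that represents $\psi_k$ has norm at most $1+2\eta/\kappa\le2/\kappa$. By~\eqref{eq:basic},
\begin{equation}\label{eq:weak}
\sum_a\langle\D,\B_a\rangle_k^2=\|\Psi\D\|_F^2\le2\psi_k/\kappa .
\end{equation}

\paragraph*{Drift of $\psi_k^q$}
By Taylor's theorem, $(\psi_k+\Delta_{ka})^q-\psi_k^q\le q\psi_k^{q-1}\Delta_{ka}+R_{ka}$, where
\[
R_{ka}:=\tfrac12q^2\Delta_{ka}^2\big(\sqrt{\psi_k}+|\H_a|_k\big)^{2q-4}.
\]
By~\eqref{eq:lin}, the linear terms contribute at most $-20L\psi_k^q$ to $\G\psi_k^q$. For the remainders, call the pair $(k,a)$ \emph{small} if $\sqrt\theta f_a\le\psi_k$, and \emph{large} otherwise.

For a small pair, \eqref{eq:jump} and~\eqref{eq:stand} give $|\H_a|_k^2\le2\eta^2\sqrt\theta\,\psi_k/\kappa\le\psi_k/q^2$. So the last factor in $R_{ka}$ is at most $e^2\psi_k^{q-2}$. Also $\Delta_{ka}^2\le8\eta^2f_a\langle\D,\B_a\rangle_k^2+2|\H_a|_k^4$. By~\eqref{eq:weak} and~\eqref{eq:qv},
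\[
\theta\sum_{a:\,(k,a)\text{ small}}\Delta_{ka}^2\le\frac{24\eta^2\sqrt\theta}{\kappa}\psi_k^2,
\qquad\text{and hence}\qquad
\theta\sum_{a:\,(k,a)\text{ small}}R_{ka}\le100\epsilon^{-5}\sqrt\theta\,\psi_k^q\le\psi_k^q .
\]

For a large pair, both $\psi_k$ and $|\H_a|_k^2$ are at most $\sqrt\theta f_a$. Using $|\Delta_{ka}|\le2|\H_a|_k(\sqrt{\psi_k}+|\H_a|_k)$ and~\eqref{eq:jump}, we get
\[
R_{ka}\le2(q\eta)^2W_{ki}(4\sqrt\theta)^{q-1}f_a^q .
\]
Sum over $k$, then over $a$ using~\eqref{eq:dom}. Since $q-1\ge q/2$, the assumption~\eqref{eq:stand} gives
\[
\Gamma^q\,\theta\sum_{(k,a)\text{ large}}R_{ka}\le4\epsilon^{-5}\big(32\,\Gamma\theta^{1/4}\big)^q\Phi\le\epsilon^3\Phi .
\]

We conclude that $\G\sum_k(\Gamma\psi_k)^q\le-\sum_k(\Gamma\psi_k)^q+\epsilon^3\Phi$. Adding~\eqref{eq:driftx} and the two column bounds gives $\G\Phi\le-(1-8\epsilon^3)\Phi$, which proves~\eqref{eq:drift}.\qed

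\subsection{Proof of Lemma~\ref{lem:spec}}

We use the following result~\cite[Theorem~3.1]{bvh}. Let $\X$ be an $n_1\times n_2$ matrix with independent centered Gaussian entries. Let $\sigma^2$ be the largest sum of the variances along a row or column, and let $\sigma_*^2$ be the largest variance. Then $\E\|\X\|\le c(\sigma+\sigma_*\sqrt{\log n})$. By Gaussian concentration and $d\ge\log n$, this implies
\begin{equation}\label{eq:bvh}
(\E\|\X\|^d)^{1/d}\le c(\sigma+\sigma_*\sqrt d).
\end{equation}

Scale $\Z$ so that $\|\Z\|_\diamond=1/\theta$. Then $|Z_a|\le1$, and the sum of $Z_a^2$ along any line is at most $1/\theta$. Let $\N''$ be an independent copy of $\N'$, and let $\bar\N:=\N'+\N''$. By Jensen's inequality, we may replace $\N'-\E\N'$ with $\N'-\N''$. Given $\bar\N$, each $N'_a-N''_a$ is a sum of $\bar N_a$ independent signs. A second use of Jensen's inequality replaces these signs with standard Gaussians, at the cost of a factor $\sqrt{\pi/2}$.

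We can now apply~\eqref{eq:bvh} conditionally on $\bar\N$, with variances $\bar N_aZ_a^2$. The $\bar N_a$ are independent Poisson variables with mean at most $2\theta d$. Using $e^x-1\le2x$ on $[0,1]$ and $e^\ell=1/\theta$, we get
\[
\E e^{\sigma^2}\le2ne^{4d}\le e^{6d},\qquad\E e^{\ell\sigma_*^2}\le n^2e^{2d}\le e^{6d}.
\]
So $\sigma^2$ and $\ell\sigma_*^2$ have $L^d$ norms at most $cd$. The quantity in the lemma is thus at most $c(\sqrt d+d/\sqrt\ell)$. This proves the claim, since $\ell\le d$.\qed

\section{Proofs of Propositions~\ref{prop:lower} and~\ref{prop:rankone}}\label{app:lower}

Assume $n=n_1\ge n_2$ in the first two subsections.

\subsection{Proof of Proposition~\ref{prop:lower}}

We build $\V$ row by row with the spectral tetris construction of~\cite{tetris}. Let $k$ be the first column whose squared norm is still below one, and let $x>0$ be its deficit.
\begin{itemize}
\item If $x\ge\theta$, append the row $\sqrt\theta\,\e_k^\top$.
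\item If $x<\theta$ and $k<r$, append the two rows $\sqrt{x/2}\,\e_k^\top\pm\sqrt{\theta-x/2}\,\e_{k+1}^\top$. This does not overfill column $k+1$, because $2\theta\le1$.
\item If $x<\theta$ and $k=r$, append the row $\sqrt x\,\e_r^\top$.
\end{itemize}
Every row except possibly the last has squared norm $\theta$. So we use $\lceil r/\theta\rceil\le n_2$ rows, and we pad with zeros. The columns $\bm v_1,\dots,\bm v_r$ are orthonormal, each has at most $1/\theta+4$ nonzero entries, and those with odd index have disjoint supports.

The same construction with $r/n_1$ in place of $\theta$ gives a matrix $\U$ whose rows all have squared norm $r/n_1$. After multiplying it on the right by a generic orthogonal matrix, we may assume that it has no zero entry.

Say that a pair $(i,k)$ with $k$ odd is \emph{missed} if row $i$ has no observation in the support of $\bm v_k$. These are at least $nr/2$ independent events, each with probability at least $(1-p)^{1/\theta+4}$. Let $J$ be the number of missed pairs.

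For the first part, take $\M=\U\V^\top$. If $(i,k)$ is missed, then $\pm\e_i\bm v_k^\top\in T$ are feasible directions. The directional derivatives of the nuclear norm along them are $\pm U_{ik}\ne0$, so $\M$ is not optimal. Finally, $\mathbb P(J=0)\le e^{-\Lambda/2}$.

For the second part, take $\M=(\U+\zeta\bm R)\V^\top$, where $\bm R$ is an $n_1\times r$ matrix of independent uniform signs. Since $\mu_0>1$, all these matrices have rank $r$ and obey~\eqref{eq:inc} when $\zeta>0$ is small enough. Given the observations, the signs at the missed pairs remain independent and uniform. So any estimator is correct with average probability at most $\E2^{-J}\le e^{-\Lambda/4}$.\qed

\subsection{The case $\theta>\frac12$}

The corollaries also need the bound
\begin{equation}\label{eq:dense}
\Pf\ge1-\exp(-n(1-p)^6)\qquad\text{for }\theta>\tfrac12 .
\]
By the argument above, it suffices to find an admissible row space that contains a unit vector $\bm v_1$ with at most six nonzero entries.

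If $r\le n_2/2$, use the construction with $\frac12$ in place of $\theta$. If $n_2/2<r<n_2$, apply the construction with rank $n_2-r$ and squared row norms $1-r/n_2$, and take the orthogonal complement of its column space. This complement is admissible, and it contains $\e_1-\e_2$ because the first two constructed rows are equal. The case $r=n_2$ is trivial. Taking complements also supplies $\U$ when $r>n_1/2$.

\subsection{Proof of Proposition~\ref{prop:rankone}}

Each row independently has exactly one observation with probability
\[
np(1-p)^{n-1}=(1+o(1))\sqrt{\log n}/n .
\]
So, with probability tending to one, some row $i$ has a single observation $(i,j)$. If $\M$ were optimal, some subgradient $\Y$ of the nuclear norm at $\M$ would be supported on $\Omega$. It would satisfy $\|\Y\|\le1$ and $\Y\V=\U$. The second condition forces $Y_{ij}=\sqrt{n/(n-1)}>1$, which contradicts the first.\qed

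\section{Proofs of the Corollaries}\label{app:cor}

\subsection{Proof of Corollary~\ref{cor:thr}}

The case $p=1$ is trivial. If $(1+\epsilon)p_*\le p<1$, then $\theta\log(nr)\le\log(1+1/\epsilon)$, so $\theta\to0$. Convexity of $p\mapsto\log\frac1{1-p}$ gives $(1-p)^{1/\theta}\le(nr)^{-1-\epsilon}$. Now apply Theorem~\ref{thm:main} with $\epsilon/4$.

If $p\le(1-\epsilon)p_*$, then $1-p\ge\epsilon$, and convexity gives $(1-p)^{1/\theta}\ge(nr)^{-1+\epsilon}$. So $\Lambda\ge\epsilon^4(nr)^\epsilon$. The claim follows from Proposition~\ref{prop:lower} and~\eqref{eq:dense}.\qed

\subsection{Proof of Corollary~\ref{cor:win}}

We have $\Lambda\ge e^{-\omega}/16$. So the lower bounds follow from Proposition~\ref{prop:lower} and~\eqref{eq:dense}.

For the upper bounds we may assume $\omega\ge0$, and then $\theta\le1/\log n$. By Theorem~\ref{thm:main}, for any admissible $\epsilon$,
\[
\Pf\le2^{34}c_1e^{-\omega}+\frac{n^{2\epsilon}}{n\theta}\,e^{-\omega/2}.
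\]
If $\theta>n^{-1/2}$, take $\epsilon=\frac1{10}$; the second term is then at most $n^{-3/10}$. Otherwise take $\epsilon=(\frac12\log n)^{-1/c_0}$. Since $n\theta\ge\mu_0r$, the second term is then at most $\exp(4\log^{1-1/c_0}n-\omega/2)/(\mu_0r)$. Both parts follow with $c_2=1/(2c_0)$.\qed

\subsection{Proof of Corollary~\ref{cor:clu}}

A diagonal block of size $K'\ge K$ is a rank-one matrix with $\theta=1/K'$. By Theorem~\ref{thm:main} and a union bound, every diagonal block is the unique solution of its own completion program, except with probability $cn(1-p)^{(1-\epsilon)K}$. Every off-diagonal block contains an observation, except with probability $\min\{1,n^2(1-p)^{K^2}\}\le n(1-p)^K$.

Suppose both events hold, and let $\X$ be feasible with $\|\X\|_*\le\|\M\|_*=n$. The nuclear norm of $\X$ is at least the sum of the nuclear norms of its diagonal blocks. So these blocks are all-ones matrices, and $\|\X\|_*=\operatorname{tr}\X$. Hence $\X$ is symmetric positive semidefinite, and it is the Gram matrix of unit vectors that coincide within each cluster. Each off-diagonal block of $\X$ is therefore constant. Since it contains an observed zero, $\X=\M$.

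For the lower bound, each row independently has no observation in its own cluster with probability $(1-p)^K$. In that event $\M$ is not optimal, by the directional derivative argument in Appendix~\ref{app:lower}.\qed

\end{document}
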